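\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Positive Curvature on $S^2\times S^2\times S^3$]{Short Fibers and Positive Curvature on $S^2\times S^2\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Riemannian metric of positive sectional curvature on $S^2\times S^2\times S^3$.
\end{abstract}

\maketitle

Until recently, no product of closed manifolds of positive dimension was known to carry positive sectional curvature. Brendle and Hung have now found such a metric on $S^2\times S^2$ (\cite{BH}), and $S^2\times S^3$, $S^3\times S^3$ and $S^7\times S^7$ have followed (\cite{GFL1}, \cite{GFL2}, \cite{LP1}). These are all symmetric spaces of rank two. They leave open the generalized Hopf problem in higher rank: can a compact symmetric space of rank at least three admit a positively curved metric?

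Our approach comes from the proof by Ou and Wilhelm that horizontally homothetic submersions of compact nonnegatively curved manifolds have constant dilation (\cite{OW}). They observe that the $\nabla T$ term of the vertizontal curvature is a total derivative along a horizontal geodesic. It therefore averages to zero, and the other terms decide the sign. We use this observation constructively. Because the term is a derivative, we can choose it so as to spread out curvature that is positive only on average.

Their paper also starts from the fact that the vertical gradient of the dilation contributes a square to the horizontal curvature equation. That square lowers the curvature of the total space. If it is an \emph{angle} between horizontal vectors that varies along the fibers, the square has the opposite sign, and it is large when the fibers are short. Together these two facts answer the question.

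\medskip

\noindent\textbf{Main Theorem}. \emph{The manifold $S^2\times S^2\times\R P^3$, and hence also $S^2\times S^2\times S^3$, admits a smooth Riemannian metric of positive sectional curvature.}

\medskip

To our knowledge these are the first such metrics on a symmetric space of rank three, or on a product of three manifolds.

Several of our tools have precedents. We minimize curvature over disks transverse to the set of flat planes, as in \cite{BH} and \cite{LP1}. Fang and Wu use an anisotropic metric on a group to remove a last circle of flats (\cite{FW}), and the Euler top plays that role here. Our criterion for a principal bundle to be positively curved is that of Chaves, Derdzinski and Rigas (\cite{CDR}), with an added Hessian term of the kind found in \cite{Ta} and \cite{HLY}. Circle bundles over a base with flat planes are treated in \cite{GFL1} and \cite{Ot}, and positively curved submersions onto $S^2$ in \cite{CGS} and \cite{LP2}. We need finer information than these papers state, so we prove everything from O'Neill's equations (\cite{On}) and those of Gauss and Codazzi.

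We begin with a positively curved principal $SO(3)$--bundle $P\to S^2$ with short fibers. The quotient
\[
M=(P\times P)/SO(3)\cong S^2\times S^2\times SO(3)
\]
is nonnegatively curved, and its flat planes form a $9$--dimensional manifold. We perturb its metric three times. The first perturbation cuts the dimension of this set to $7$, the second leaves only planes tangent to two $3$--tori, and the third removes these.

We write $\curv(A,B)=\ip{R(A,B)B}{A}$ for the unnormalized sectional curvature. The letters $c$ and $C$ denote positive constants that may change from line to line. We first work on an oriented $2$--sphere $S$ with Gauss curvature $K>0$ and complex structure $J$. For a unit vector $X$ we put $Y=JX$.

\begin{definition}\label{conn}
Let $E=TS\oplus\R e_0$, oriented so that $X\times Y=e_0$. A function $\omega$ on $S$ determines a metric connection on $E$ by
\[
\nabla_XU=\nabla^S_XU-\omega\ip{X}{U}e_0,\qquad \nabla_Xe_0=\omega X\qquad (U\in\Gamma(TS)).
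\]
For a function of a unit vector $X$ and vectors $v,w\in E$, we let $D$ denote the derivative obtained by following the geodesic of $X$ and parallel translating $v$ and $w$.
\end{definition}

A direct computation gives $R^\nabla(X,Y)v=-Z\times v$, where
\[
Z=(K-\omega^2)e_0+\grad\omega .
\]
The useful feature of this connection is that, whatever $\omega$ is, \emph{the section $Y$ of $E$ is parallel along the geodesic of $X$}.

Given a function $\rho$ on $S$ and a smooth field of quadratic forms
\[
H(v,w)=h(v,v)+2h'(v,w)+h''(w,w)
\]
on $E\oplus E$, we set, for $v\in E$ and $w\in\R Y$,
\begin{equation}\label{defF}
f=\ip{Z}{v}+d\rho(w),\qquad \cF(X,v,w)=f^2-\frac{(Df)^2}{K}+D^2H .
\end{equation}
The last term is the total derivative that we are free to choose. The next example shows how it will be used.

\begin{example}\label{freq}
Suppose $f=f_0+f_{1/2}+f_1$, where $Df_0=0$ and $D^2f_r=-r^2f_r$. Put
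\[
H_0=f_{1/2}^2+8f_0f_{1/2}+2f_0f_1+\tfrac12f_1^2+\tfrac83\bigl(f_{1/2}f_1+Df_{1/2}\,Df_1\bigr).
\]
Since $D(f_{1/2}f_1+Df_{1/2}\,Df_1)=\frac34f_{1/2}\,Df_1$, we get
\[
f^2-(Df)^2+D^2H_0=f_0^2+\tfrac12f_{1/2}^2+(Df_{1/2})^2 .
\]
\end{example}

To gain positivity where $f_0=0$ we will make the great circles drift. Let
\[
Q=\operatorname{diag}(Q_1,Q_2,Q_3)=\operatorname{diag}(2,1,-1),
\]
with adjugate $Q^*=\operatorname{diag}(-1,-2,2)$, and let $W(m)=Qm\times m$ be Euler's vector field on $\R^3$. We write $W^2\varphi$ for the second derivative of a function $\varphi$ along its flow. On the unit sphere, $|W|$ is comparable to the distance from $\{\pm e_1,\pm e_2,\pm e_3\}$. Put
\[
e'=(0,2,1),\qquad e=e_1+e',\qquad \Pi=\operatorname{span}\{e_1,e'\}.
\]
Note that $Q^*$ is negative definite on $\Pi$.

\begin{lemma}\label{euler}
Fix a sufficiently small $\alpha>0$. Let $G=1+\alpha Q^*$ and $\varphi_\zeta(m)=\ip{\zeta}{m}\ip{G\zeta}{m}$. Then for $\zeta\in\Pi$ and $|m|=1$,
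\[
W^2\varphi_\zeta\ \geq\ c\,|W|^2|\zeta|^2-C\,|\ip{\zeta}{m}|\,|W|\,|\zeta| .
\]
\end{lemma}

\begin{proof}
First let $\zeta$ be a unit vector that is perpendicular to $m$, and so close to $\Pi$ that $\ip{Q^*\zeta}{\zeta}\leq-c$. Let $q_{ij}$ be the entries of $Q$ in the frame $(\zeta,m,\zeta\times m)$. In this frame, with dots for derivatives along $W$,
\begin{gather*}
\dot m=(-q_{23},0,q_{12}),\qquad \ip{\zeta}{\ddot m}=q_{12}(q_{22}-q_{33})+q_{13}q_{23},\\
\ip{Q^*\zeta}{m}=q_{13}q_{23}-q_{12}q_{33},\qquad \ip{Q^*\zeta}{\zeta}=q_{22}q_{33}-q_{23}^2 .
\end{gather*}
Hence
\begin{align*}
W^2\varphi_\zeta&=2\ip{\zeta}{\dot m}\ip{G\zeta}{\dot m}+\ip{\zeta}{\ddot m}\ip{G\zeta}{m}\\
&=2q_{23}^2+\alpha\Bigl(q_{12}^2\bigl(q_{33}^2-\ip{Q^*\zeta}{\zeta}\bigr)+O\bigl(q_{23}^2+|q_{12}q_{23}|\bigr)\Bigr).
\end{align*}
For small $\alpha$ this is at least $c\,(q_{12}^2+q_{23}^2)=c\,|W|^2$.

In general, $W^2\varphi_\zeta$ is a quadratic form in $\zeta$ whose coefficients are $O(|W|)$. If $|\ip{\zeta}{m}|/|\zeta|$ is small, we apply the first case to $\zeta-\ip{\zeta}{m}m$. Otherwise the inequality holds as soon as $C$ is large.
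\end{proof}

All of our data come from the following proposition.

\begin{proposition}\label{surface}
There are a metric on $S$, as close as we like to the unit round metric, a simple closed geodesic $\gamma$, and choices of $\omega$, $\rho$ and $H$ with the following properties. Let $d(X)$ be the distance in the unit tangent bundle from $X$ to the set of unit vectors tangent to $\gamma$.
\begin{enumerate}
\item[(a)] $\cF(X,v,w)\geq c\,\bigl(|v|^2+d(X)^2|w|^2\bigr)$.
\item[(b)] The form $d\rho$ vanishes on the normal of $\gamma$. Moreover, $H(v,w)$ is a quadratic form in $v$ and in two linear functions of $w$, both of which vanish on the normal of $\gamma$.
\item[(c)] $\int_\gamma\omega=\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S\subset\R^3$ be the unit sphere. To a covector $\xi$ at $x$ we associate $m=x\times\xi$, and for small $\mu>0$ we give $S$ the cometric $|m|^2+\mu\ip{Qm}{m}$. From now on $m$ belongs to the covector dual to $X$. Hamilton's equations give
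\begin{equation}\label{drift}
Dm=\mu W(m).
\end{equation}
Also $Y=j(x)\,m$, where $j=1+O(\mu)$ is the ratio of the round area form to the new one. The coordinate reflections are isometries, so the circles $\gamma_i=\{x_i=0\}$ are geodesics, and $m$ is a multiple of $e_i$ along $\gamma_i$. We take
\[
\gamma=\gamma_1,\qquad \omega=\frac{\pi}{\operatorname{length}(\gamma)}+\mu^2\ip{e}{x},\qquad \rho=\ip{e'}{x}+\eta\,x_2x_3 .
\]

For $v\in E$ let $\bar v\in\R^3$ be its tangential part divided by $j$, so that $\bar Y=m$. With $\beta(x,y)=x_2y_3+x_3y_2$, put
\begin{gather*}
a=\ip{v}{e_0},\qquad u=\eta\,\beta(x,\bar w),\\
\ell=\mu^2\ip{e}{\bar v}+\ip{e'}{\bar w},\qquad \ell'=\mu^2\ip{Ge}{\bar v}+\ip{Ge'}{\bar w},
\end{gather*}
and
\begin{align*}
H={}&c_0\mu^{-2}\ell\ell'+\tfrac9{16}a^2+6a\ell+2\ell u+\tfrac12u^2+2au\\
&+\eta\,\beta(\bar v+\mu^{-2}\bar w,\bar w)+\mu\,(\chi_2\bar w_2^2+\chi_3\bar w_3^2).
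\end{align*}
We will choose, in this order, small constants $c_0>0$ and $\eta>0$, functions $\chi_2,\chi_3$ on $S$, and $\mu$. The form $H$ involves $w$ only through $\bar w_2$ and $\bar w_3$, and $d\rho(Y)$ is linear in $m_2$ and $m_3$. This gives (b). Part (c) follows from the antipodal symmetry of the metric.

To prove (a), write
\[
v=ae_0+bX+\mu^{-2}nY,\qquad w=sY,\qquad \zeta=ne+se'=ne_1+(n+s)e'.
\]
Then $Da=\omega b$, $Db=-\omega a$ and $Dn=Ds=0$. We regard $\cF=\cF_\mu$ as a function of $(x,m/|m|)$ and of $(a,b,n,s)\in S^3$, so that its domain is compact and independent of $\mu$. We have
\[
f=(K-\omega^2)a+j\bigl(\ip{\zeta}{m}+\eta s\,\beta(x,m)\bigr)+\mu^2b\ip{e}{X}.
\]
The only part of $H$ that is singular at $\mu=0$ is
\[
\mu^{-2}\bigl(c_0\varphi_\zeta(m)+\eta(n+s)s\,\beta(m,m)\bigr).
\]
By (\ref{drift}), $\cF_\mu$ therefore extends smoothly to $\mu=0$.

At $\mu=0$ we have $K=1$ and $\omega=\frac12$, and Example \ref{freq} applies with $f_0=\ip{\zeta}{m}$, $f_{1/2}=\frac34a$ and $f_1=\eta s\,\beta(x,m)$. It gives
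\begin{align*}
\cF_0={}&\tfrac9{32}a^2+\tfrac9{64}b^2+\ip{\zeta}{m}^2+c_0W^2\varphi_\zeta\\
&+c_0D^2\Bigl[b\bigl(\ip{e}{X}\ip{G\zeta}{m}+\ip{Ge}{X}\ip{\zeta}{m}\bigr)\Bigr]\\
&+\eta(n+s)s\,W^2\beta(m,m).
\end{align*}
Since $G$ is diagonal, the second line is bounded in absolute value by
\[
Cc_0\bigl(|a|+|b|\bigr)\bigl(|\ip{\zeta}{m}|+|W||\zeta|\bigr).
\]
By Lemma \ref{euler} we can fix $c_0$ so small that the first two lines add up to at least
\[
c\,\bigl(a^2+b^2+\ip{\zeta}{m}^2+|W|^2|\zeta|^2\bigr).
\]
This is comparable to the squared distance from $\Lambda_1\cup\Lambda_2\cup\Lambda_3$, where
\begin{align*}
\Lambda_1&=\{X\text{ tangent to }\gamma_1,\ a=b=n=0\},\\
\Lambda_i&=\{X\text{ tangent to }\gamma_i,\ a=b=n+s=0\}\qquad(i=2,3).
\end{align*}
The third line vanishes to second order on $\Lambda_2$ and $\Lambda_3$, where both $n+s$ and $W$ vanish. It also does so on $\Lambda_1$, because $\beta(m,m)$ vanishes to second order at $\pm e_1$. So we can fix $\eta$ so small that $\cF_0$ obeys a lower bound of the same form.

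The set $\Lambda_1$ is invariant under the flow of $D$, and by (b) every $\cF_\mu$ vanishes to second order on it. Since $\cF_\mu\to\cF_0$ in $C^2$, for small $\mu$ we have $\cF_\mu\geq c\operatorname{dist}(\cdot,\Lambda_1)^2$ outside any fixed neighborhood of $\Lambda_2\cup\Lambda_3$.

On $\Lambda_i$, for $i=2,3$, we average. Here $v$ and $w$ are parallel and periodic along $\gamma_i$, so $D^2H$ integrates to zero. For any function $y$ on $\gamma_i$ it follows that
\[
\int_{\gamma_i}\cF_\mu=\int_{\gamma_i}\Bigl((f-\dot y)^2-K\bigl(y+\dot f/K\bigr)^2\Bigr)-\int_{\gamma_i}\bigl(\dot y^2-Ky^2\bigr).
\]
We have $f=\pm\eta s\,x_{i'}+O(\mu)$, where $\{i,i'\}=\{2,3\}$. Vary $\gamma_i$ through the great circles with poles $\cos t\;e_i+\sin t\;e_1$. Their lengths are
\[
L(t)=2\pi-\pi\mu\bigl(Q_i+(Q_1-Q_i)\sin^2t\bigr)+O(\mu^2),
\]
and the normal component of the variation field is $\pm x_1+O(\mu)$. Let $y$ be $\pm\eta s$ times this component, with the sign for which $\dot y=f+O(\mu)$. Then $\dot f=-y+O(\mu)$, so the first integral on the right is $O(\mu^2)$. The second equals $\eta^2s^2L''(0)$. Thus
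\[
\int_{\gamma_i}\cF_\mu=2\pi\mu\,\eta^2s^2(Q_1-Q_i)+O(\mu^2).
\]
So the restriction of $\partial_\mu\cF_\mu|_{\mu=0}$ to $\Lambda_i$ has positive mean. It is a function on $\gamma_i$, since $\cF$ is even in $X$ and in $(v,w)$. The last term of $H$ contributes $s^2\ddot\chi_i$ to it, and we choose $\chi_i$ to make it a positive constant. Near $\Lambda_i$, with $t=\operatorname{dist}(\cdot,\Lambda_i)$, we then have
\[
\cF_\mu\geq ct^2+\mu(c-Ct)-C\mu^2>0
\]
for small $\mu$. Hence $\cF_\mu\geq c\,(a^2+b^2+n^2+s^2d(X)^2)$ everywhere, which gives (a).
\end{proof}

We now fix these data. From here on $c$, $C$ and the constants in $O(\cdot)$ do not depend on the parameter $\eps$ introduced next, while $C_\eps$ may.

Let $P$ be the bundle of oriented orthonormal frames of $E$. We identify its adjoint bundle with $E$ by the cross product. The connection form $\theta$ then takes values in $E$, and $\theta([X,Y])=Z$ for horizontal lifts. For small $\eps>0$ we give $P$ the $SO(3)$--invariant metric
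\[
g_S+\ip{I\theta}{\theta},\qquad I=\bigl(\eps^{-2}+\tfrac12h\bigr)^{-1}.
\]
We describe a vertical vector $V$ by $v=\frac12I\theta(V)$, so that $|v|$ is comparable to $\eps|V|$. Along a horizontal geodesic, if $\theta(V)$ is parallel, the Koszul formula gives
\begin{equation}\label{LC}
\nabla_XY=\tfrac12Z^{vert},\qquad \nabla_XV=-\ip{Z}{v}Y+\bigl(\tfrac12I^{-1}(DI)\,\theta(V)\bigr)^{vert}.
\end{equation}
Here $U^{vert}$ is the vertical vector on which $\theta$ has the value $U$. Note that $I^{-1}DI=O(\eps^2)$.

\begin{lemma}\label{Ppos}
On $P$ we have
\begin{equation}\label{jacobi}
\begin{split}
\curv(X,yY+V)={}&Ky^2+2yD\ip{Z}{v}+\ip{Z}{v}^2+D^2h(v,v)\\
&+O(\eps^2)\bigl(y^2+|v|^2\bigr).
\end{split}
\end{equation}
For small $\eps$ this is at least $c\,(y^2+|v|^2)$, and $P$ has positive sectional curvature.
\end{lemma}

\begin{proof}
O'Neill's horizontal equation gives the coefficient of $y^2$. The field $V$ in (\ref{LC}) is a Jacobi field, so $R(V,X)X=-\nabla_X\nabla_XV$. Pairing this with $Y$ gives the cross term. Pairing it with $V$ gives $|\nabla_XV|^2-\frac12\ip{(D^2I)\theta(V)}{\theta(V)}$, and $D^2I=-\frac12I(D^2h)I+O(\eps^6)$. This proves (\ref{jacobi}). The lower bound follows by completing the square in $y$ and using Proposition \ref{surface}(a) with $w=0$.

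On unit vectors, O'Neill's tensors satisfy $A=O(\eps)$ and $T=O(\eps^2)$. A horizontal covariant derivative preserves these orders, and a vertical one costs a factor $\eps^{-1}$. By O'Neill's equations, the components of $R$ with one or three vertical entries are $O(\eps)$, and those with two are $O(1)$. The vertizontal sectional curvatures are $O(\eps^2)$, and the vertical ones are $\frac14\eps^{-2}+O(1)$.

Every plane has an orthonormal basis $\cos t\,X+\sin t\,U$, $\sin t'\,Y+\cos t'\,V$, with $U,V$ orthonormal and vertical. Its bivector is
\[
a_1X\wedge Y+a_2X\wedge V+a_3U\wedge Y+a_4U\wedge V,\qquad a_1a_4=a_2a_3,
\]
and we may assume that $|a_2|\geq|a_3|$. Its curvature is at least $c\,(a_1^2+\eps^{-2}a_4^2)-C\eps^2$. If that curvature were nonpositive, then $a_1=O(\eps)$ and $a_4=O(\eps^2)$, so $|a_2|\geq\frac12$ and $a_3=O(\eps^3)$. The terms that contain $a_3$ or $a_4$ would add up to at least $-C\eps^3$, while by (\ref{jacobi}) the others add up to at least $c\,\eps^2$. This is a contradiction.
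\end{proof}

Let $(M,g_0)$ be the Riemannian quotient of $P\times P$ by the diagonal action. Subscripts $1$ and $2$ now refer to the two factors. A point of $M$ is a point of $S\times S$ together with an orientation preserving isometry between the two fibers of $E$, and we use this isometry to identify them. Since $E$ is trivial,
\[
M\cong S^2\times S^2\times SO(3)=S^2\times S^2\times\R P^3 .
\]
The metric is
\[
g_0=g_S+g_S+\ip{I\theta}{\theta},\qquad\text{where now}\quad \theta=\theta_1-\theta_2,\quad I^{-1}=I_1^{-1}+I_2^{-1}=2\eps^{-2}+O(1).
\]
Horizontal lifts from different factors commute. Formula (\ref{LC}) holds on $M$ for the first factor, and it holds for the second after $\theta$ is replaced by $-\theta$.

Let $\cZ$ be the compact manifold of pairs $(X_1,X_2)$, where $X_i$ is the horizontal lift to a point of $M$ of a unit vector of the $i$--th sphere. Every plane near those of $\cZ$ is spanned by $X_1+N_2$ and $X_2+N_1$ for some point of $\cZ$ and some small vectors
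\[
N_i=y_iY_i+V_i,\qquad V_i\text{ vertical}.
\]
We write $N=(N_1,N_2)$ and put
\[
v_1=\tfrac12I\theta(V_1),\qquad v_2=-\tfrac12I\theta(V_2),\qquad |N|_0^2=\sum_i\bigl(y_i^2+|v_i|^2\bigr).
\]

\begin{lemma}\label{zero}
The metric $g_0$ is nonnegatively curved, and its flat planes are exactly the planes $X_1\wedge X_2$. Each is tangent to a totally geodesic flat $\Sigma$, the horizontal lift of a product of two geodesics. The quadratic part $q(N)$ of $\curv(X_1+N_2,X_2+N_1)$ is at least the sum of the expressions (\ref{jacobi}) for $(X_1,y_1,v_1)$ and $(X_2,y_2,v_2)$. In particular, $q(N)\geq c\,|N|_0^2$.
\end{lemma}

\begin{proof}
A vector of $P\times P$ is perpendicular to the diagonal orbits when $I_1\theta_1+I_2\theta_2=0$, and then $I_1\theta_1=I\theta$. By Lemma \ref{Ppos} and O'Neill's equation, the lift of a flat plane projects to a line in each factor. So it is spanned by vectors $(A_1,0)$ and $(0,A_2)$, and these must satisfy $\theta_i(A_i)=0$. Conversely, a product of horizontal geodesics is a totally geodesic flat that is perpendicular to the orbits.

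To first order in $N$, the lifted bivector projects to $\pm X_i\wedge(y_iY_i+\tilde V_i)$ in the $i$--th factor, where $\frac12I_i\theta_i(\tilde V_i)=v_i$. This gives the bound on $q$.
\end{proof}

For a metric $g$ near $g_0$, let $\Phi(g):\cZ\to\R$ be the minimum of $\curv_g(X_1+N_2,X_2+N_1)$ over a fixed small ball of vectors $N$. By Lemma \ref{zero} and the implicit function theorem, this minimum is attained at the only critical point in the ball, and it is smooth on $\cZ$ and in any parameters on which $g$ depends. Planes away from $\cZ$ remain positively curved. So \emph{$g$ has positive curvature if $\Phi(g)>0$.}

Let $k$ be a symmetric $2$--tensor. In arclength coordinates on $\Sigma$, the first variation of the intrinsic curvature of $\Sigma$ in the direction $k$ is
\[
F(k)=\partial_1\partial_2k_{12}-\tfrac12\partial_1^2k_{22}-\tfrac12\partial_2^2k_{11}.
\]
Extend $X_i$ and $Y_i$ off $\Sigma$ as lifts of Fermi coordinate fields. By the Koszul formula, the first variation $B$ of the second fundamental form of $\Sigma$ satisfies, for normal $U$,
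\begin{equation}\label{koszul}
\begin{split}
2\ip{B_{ij}}{U}={}&X_ik(X_j,U)+X_jk(X_i,U)-Uk(X_i,X_j)\\
&-k([X_i,U],X_j)-k([X_j,U],X_i).
\end{split}
\end{equation}
We define
\begin{align*}
\lambda(N)&=\ip{\nabla_{X_2}B_{11}-\nabla_{X_1}B_{12}}{N_1}+\ip{\nabla_{X_1}B_{22}-\nabla_{X_2}B_{12}}{N_2},\\
\Gamma(k,k)&=|B_{12}|^2-\ip{B_{11}}{B_{22}}+\min_N\bigl(q(N)+2\lambda(N)\bigr),
\end{align*}
and extend $\Gamma$ to a symmetric bilinear form. We call $k$ \emph{mixed} if $k_{11}=k_{22}=0$ on all of $\cZ$.

\begin{lemma}\label{second}
If $k$ is mixed, then
\[
\Phi\bigl(g_0+tk+t^2\tilde k+O(t^3)\bigr)=tF(k)+t^2\bigl(\Gamma(k,k)+F(\tilde k)\bigr)+\cdots,
\]
where the remainder is $t^3$ times a smooth function.
\end{lemma}

\begin{proof}
The metric $ds_1^2+2\sin\phi\,ds_1ds_2+ds_2^2$ has
\begin{equation}\label{cheb}
\curv(\partial_1,\partial_2)=\cos\phi\;\partial_1\partial_2\phi .
\end{equation}
This is odd in $\phi$, so a mixed tensor makes no quadratic contribution to the intrinsic curvature of $\Sigma$. By the equations of Gauss and Codazzi, the Taylor polynomial of degree two of $\curv(X_1+N_2,X_2+N_1)$ in $(t,N)$ is then
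\[
tF(k)+t^2\bigl(F(\tilde k)+|B_{12}|^2-\ip{B_{11}}{B_{22}}\bigr)+2t\lambda(N)+q(N).
\]
It remains to minimize over $N$.
\end{proof}

The large terms in $\Gamma$ will come from the vertical part $B^{vert}$ of $B_{12}$. We collect everything else in
\[
\|k\|=|B_{11}|+|B_{22}|+|B_{12}-B^{vert}|+\max_{|N|_0=1}|\lambda(N)| .
\]
Since $q\geq c\,|N|_0^2$, at each point of $\cZ$ we have
\begin{equation}\label{split}
\bigl|\Gamma(k,\tilde k)-\ip{B^{vert}}{\tilde B^{vert}}\bigr|\leq C\,\|k\|\,\|\tilde k\| .
\end{equation}

Let $u_1$ and $u_2$ be $1$--forms on the two spheres with values in the same tensor power of $E$. They define a mixed tensor on $M$ by
\[
(u_1\cdot u_2)(A,A')=\ip{u_1(A)}{u_2(A')}+\ip{u_1(A')}{u_2(A)} .
\]
For this tensor,
\begin{equation}\label{prodF}
F(u_1\cdot u_2)=\ip{D(u_1(X_1))}{D(u_2(X_2))}.
\end{equation}
By (\ref{koszul}), the only components of $B$ that can be nonzero are
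\begin{equation}\label{prodB}
\begin{aligned}
\ip{B_{12}}{V}&=-\tfrac12V\ip{u_1(X_1)}{u_2(X_2)},\\
\ip{B_{12}}{Y_1}&=\tfrac12\ip{d^\nabla u_1(X_1,Y_1)}{u_2(X_2)},\\
\ip{B_{11}}{Y_2}&=\ip{D(u_1(X_1))}{u_2(Y_2)},
\end{aligned}
\end{equation}
and those obtained by interchanging the factors.

Our first perturbation is $k_0=2\,J\cdot J$, where $J$ is viewed as an $E$--valued $1$--form. Write $\nu_i=JX_i\in E$, and define functions on $\cZ$ by
\[
p=|\nu_1\times\nu_2|,\qquad d=\bigl(d(X_1)^2+d(X_2)^2\bigr)^{1/2},\qquad r=p+d .
\]
Then $r$ is comparable to the distance from the submanifold $\cT=\{r=0\}$.

\begin{lemma}\label{first}
The tensor $k_0$ has $F(k_0)=0$, $\|k_0\|\leq Cp$, and
\[
\ip{B^{vert}}{V}=\pm\ip{\nu_1\times\nu_2}{\theta(V)} .
\]
Consequently $\Gamma(k_0,k_0)\geq p^2/\eps^2$ for small $\eps$.
\end{lemma}

\begin{proof}
Both $\nu_i$ are parallel along $\Sigma$, so $F(k_0)=0$ and $B_{11}=B_{22}=0$. A vertical vector rotates one copy of $E$ against the other, which gives the formula for $B^{vert}$. By Definition \ref{conn}, $d^\nabla J(X,Y)=2\omega e_0$. So $\ip{B_{12}}{Y_1}=2\omega\ip{e_0}{\nu_2}$, with $\omega$ and $e_0$ taken from the first factor. This function and its derivatives along $\Sigma$ are $O(p)$, and the same holds for $\ip{B_{12}}{Y_2}$.

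To estimate $\lambda$, take $\theta(V)$ parallel. Then $\ip{B_{12}}{V}$ is constant along $\Sigma$, so (\ref{LC}) gives
\begin{align*}
\ip{\nabla_{X_1}B_{12}}{V}&=-\ip{B_{12}}{\nabla_{X_1}V}=O(p)\bigl(|v|+\eps^2|\theta(V)|\bigr)=O(p)\,|v|,\\
\ip{\nabla_{X_1}B_{12}}{Y_1}&=X_1\ip{B_{12}}{Y_1}\mp\tfrac12\ip{\nu_1\times\nu_2}{Z_1}=O(p).
\end{align*}
The second factor is treated in the same way. Finally,
\[
|B^{vert}|^2=\ip{I^{-1}(\nu_1\times\nu_2)}{\nu_1\times\nu_2}=\bigl(2\eps^{-2}+O(1)\bigr)p^2,
\]
and we apply (\ref{split}).
\end{proof}

The second perturbation uses the rest of Proposition \ref{surface}. Let $k_h$ be the symmetric tensor whose only nonzero components are
\[
k_h(V,X_2)=-h_1'\bigl(I\theta(V),JX_2\bigr),\qquad k_h(V,X_1)=h_2'\bigl(I\theta(V),JX_1\bigr).
\]
Let $k''$ be the symmetric tensor that takes the value
\[
k''(A,A)=-2h_1''(JA_2,JA_2)-2h_2''(JA_1,JA_1)
\]
on a vector $A$ that projects to $(A_1,A_2)$. Put $k'=(\rho_1+\rho_2)k_0+k_h$.

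\begin{lemma}\label{rows}
The tensor $k'$ is mixed, $F(k')=0$, and
\[
\|k'\|\leq C\,(d+p/\eps^2),\qquad |B^{vert}|\leq C\,(\eps d+p/\eps).
\]
If $\eps$ is small, then $\Gamma(k',k')+F(k'')\geq c\,d^2$ wherever $p=0$.
\end{lemma}

\begin{proof}
On $\Sigma$ the coefficient $k'_{12}$ is a constant multiple of $\rho_1+\rho_2$, so $F(k')=0$. Put $w_1=\nu_2$ and $w_2=\nu_1$. By Proposition \ref{surface}(b), the quantities $d\rho_i(w_i)$ and $h_i'(\cdot,w_i)$ are $O(r)$, and so are their derivatives along $\Sigma$.

Since $d^\nabla(\rho J)(X,Y)=2\omega\rho\,e_0-\grad\rho$, formula (\ref{prodB}) shows that the part $(\rho_1+\rho_2)k_0$ has
\[
\ip{B_{12}}{Y_i}=-d\rho_i(w_i)+O(p),\qquad \ip{B_{12}}{V}=\pm(\rho_1+\rho_2)\ip{\nu_1\times\nu_2}{\theta(V)},
\]
while its $B_{11}$ and $B_{22}$ are horizontal and $O(p)$.

For the $h_1'$ part of $k_h$ we use (\ref{koszul}) with $\theta(V)$ parallel and $v=\frac12I\theta(V)$. The derivatives of $v$ along $\Sigma$ are $O(\eps^2)|v|$, and $I\theta([X_i,Y_i])=O(\eps^2)$. Therefore
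\[
\ip{B_{12}}{V}=-Dh_1'(v,w_1)+O(\eps^2r)|v|,
\]
and all other components are $O(\eps^2r)$ on the $Y_i$ and $O(\eps^2r)|v|$ on $V$. The $h_2'$ part is symmetric to this. All of these estimates may be differentiated along $\Sigma$, and with (\ref{LC}) they give the two stated bounds.

Now let $p=0$, so that $w_i=\pm\nu_i$. The same formulas give
\begin{align*}
|B_{12}|^2-\ip{B_{11}}{B_{22}}&=\sum_id\rho_i(w_i)^2+O(\eps^2d^2),\\
\lambda(N)&=\sum_i\Bigl(y_iD\bigl(d\rho_i(w_i)\bigr)+d\rho_i(w_i)\ip{Z_i}{v_i}+D^2h_i'(v_i,w_i)\Bigr)\\
&\qquad+O(\eps^2d)|N|_0 .
\end{align*}
Also $F(k'')=\sum_iD^2h_i''(w_i,w_i)$. Let $f_i=\ip{Z_i}{v_i}+d\rho_i(w_i)$. By Lemma \ref{zero}, $\Gamma(k',k')+F(k'')$ is at least the minimum over $N$ of
\[
\sum_i\Bigl(K_iy_i^2+2y_iDf_i+f_i^2+D^2H(v_i,w_i)\Bigr)-C\eps^2\bigl(|N|_0^2+d^2\bigr).
\]
The $i$--th summand equals $K_i(y_i+Df_i/K_i)^2+\cF(X_i,v_i,w_i)$. Since $|Df_i|\leq C(|v_i|+d(X_i))$, Proposition \ref{surface}(a) shows that the sum is at least $c\,(|N|_0^2+d^2)$.
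\end{proof}

We combine these two perturbations. For $0<\sigma\leq\eps^2$ and $\kappa>0$, put
\[
\phi=2\kappa\bigl(1+\sigma(\rho_1+\rho_2)\bigr),\qquad g_\kappa=g_0+\tfrac12\sin\phi\;k_0+\kappa\sigma k_h+\kappa^2\sigma^2k''.
\]
Thus $g_\kappa=g_0+\kappa(k_0+\sigma k')+\kappa^2\sigma^2k''+O(\kappa^3)$.

\begin{proposition}\label{almost}
The flats that belong to $\cT$ are totally geodesic and flat for $g_\kappa$. If $\eps$, then $\sigma$, and then $\kappa$ are sufficiently small, we have
\[
\Phi(g_\kappa)\geq c\,\kappa^2\bigl(p^2+\sigma^2d^2\bigr),
\]
with $c$ independent of all three parameters.
\end{proposition}

\begin{proof}
Let $\Sigma$ belong to $\cT$. Along $\Sigma$, none of $k_0$, $k_h$ and $k''$ pairs a tangent vector with a normal vector, and each of them has $B=0$. For $k''$ this holds because $h''$ is quadratic in functions that vanish on the normal of $\gamma$. Also $d\phi$ vanishes on normal vectors. Since the Koszul formula is linear in the metric, $\Sigma$ is totally geodesic for $g_\kappa$. Its induced metric is
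\begin{equation}\label{torus}
ds_1^2\pm2\sin\phi\,ds_1ds_2+ds_2^2,
\end{equation}
and this is flat by (\ref{cheb}).

The tangent planes of a flat, totally geodesic surface are critical points of the sectional curvature. Indeed, the Codazzi equation shows that tilting the plane has no first order effect, and the Gauss equation shows the same for moving the surface. So $\Phi(g_\kappa)$ vanishes to second order on $\cT$.

By Lemma \ref{second}, $\kappa^{-2}\Phi(g_\kappa)$ converges in $C^2$, as $\kappa\to0$, to
\[
\Psi=\Gamma(k_0,k_0)+2\sigma\,\Gamma(k_0,k')+\sigma^2\bigl(\Gamma(k',k')+F(k'')\bigr).
\]
The last bracket vanishes to second order on $\cT$, so its differential is bounded by $C_\eps r$. Moving along the fiber to a point where $p=0$, we see from Lemma \ref{rows} that it is at least $c\,d^2-C_\eps pr$. With (\ref{split}) and Lemmas \ref{first} and \ref{rows}, this gives
\[
\Psi\geq\frac{p^2}{\eps^2}-C\sigma\Bigl(pd+\frac{p^2}{\eps^2}\Bigr)+\sigma^2\bigl(c\,d^2-C_\eps pr\bigr)\geq c\,\bigl(p^2+\sigma^2d^2\bigr)
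\]
for small $\eps$ and then small $\sigma$. Finally, $\kappa^{-2}\Phi(g_\kappa)-\Psi$ vanishes to second order on $\cT$ and tends to zero in $C^2$. So it is bounded by $r^2$ times a constant that tends to zero with $\kappa$.
\end{proof}

The remaining flats foliate two embedded $3$--tori in $M$. These lie over $\gamma\times\gamma$ and consist of the isometries that take one normal line of $\gamma$ to the other.

Orient $\gamma$. By Proposition \ref{surface}(c), the holonomy of $E$ around $\gamma$ is the rotation by $\pi$ about $Y$. So if $\xi$ is a parallel unit vector in $Y^\perp\subset E$ along $\gamma$, then $\xi\otimes\xi$ is periodic. Fix a smooth $E\otimes E$--valued $1$--form $u$ on $S$ with $u(\dot\gamma)=\xi\otimes\xi$. Our third perturbation is $k_u=u\cdot u$. On the two tori,
\[
k_u(\partial_1,\partial_2)=\ip{\xi_1}{\xi_2}^2=\cos^2\psi,
\]
where $\psi\in\R/\pi\mathbb{Z}$ is the angle from $\xi_1$ to $\xi_2$. This angle is constant on each flat.

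\begin{lemma}\label{twist}
We have $|F(k_u)|\leq Cr^2$ and
\[
|\Gamma(k_0+\sigma k',k_u)|\leq C\,(p+\sigma d)+C_\eps r^2 .
\]
On $\cT$,
\[
\Gamma(k_u,k_u)=\frac{1-\cos4\psi}{4\eps^2}+O(1).
\]
\end{lemma}

\begin{proof}
The first claim follows from (\ref{prodF}). By (\ref{prodB}), $\ip{B^{vert}}{V}=\ip{\zeta}{\theta(V)}$ for an $E$--valued function $\zeta$ on $\cZ$ that does not depend on $\eps$. On $\cT$,
\[
\zeta=\pm\ip{\xi_1}{\xi_2}\,\xi_1\times\xi_2=\pm\tfrac12\sin2\psi\;\nu_1,
\]
which is parallel along the flats. The other components of $B$ are horizontal and independent of $\eps$. The computation of $\lambda$ in Lemma \ref{first} now shows that $\|k_u\|\leq C$ on $\cT$. So (\ref{split}) gives the last claim, and $\|k_u\|\leq C+C_\eps r$ on $\cZ$.

Since $\zeta$ differs from a multiple of $\nu_1$ by $O(r)$,
\[
\bigl|\ip{I^{-1}(\nu_1\times\nu_2)}{\zeta}\bigr|\leq Cp+C_\eps r^2 .
\]
Hence $|\Gamma(k_0,k_u)|\leq Cp+C_\eps r^2$ by (\ref{split}). The vector $B^{vert}$ of $k_u$ has length at most $C/\eps$, so Lemma \ref{rows} gives $|\Gamma(k',k_u)|\leq C(d+p/\eps^2)+C_\eps r^2$. Since $\sigma\leq\eps^2$, the second claim follows.
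\end{proof}

The gain in Lemma \ref{twist} is large only on average over $\psi$. So we make $\psi$ drift along the flats, and use a total derivative once more.

\begin{proposition}\label{last}
If $\eps$ is sufficiently small, then $g_0$ is a $C^\infty$ limit of metrics with positive sectional curvature.
\end{proposition}

\begin{proof}
The parameters are chosen small in the order $\eps,\sigma,\kappa,\delta,\tau$. The constants $c$ and $C$ depend on none of them.

Replace $\omega$ by $\omega+\delta$ on the first factor, and keep $\rho$, $H$ and $u$. The manifolds $M$, $\cZ$ and $\cT$ are unchanged, and the metrics depend smoothly on $\delta$. Write $g_{\kappa,\delta}$ for the new $g_\kappa$. The first two paragraphs of the proof of Proposition \ref{almost} apply to any $\omega$. So $\Phi(g_{\kappa,\delta})$ vanishes to second order on $\cT$, and by $C^2$ continuity the lower bound of that proposition persists for small $\delta$. Along the flats of $\cT$ we now have $d\psi=\pm\delta\,ds_1$.

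For a function $\chi$ on $M$, to be chosen below, let
\[
g=g_{\kappa,\delta}+\tau\cos\phi\;k_u+\tau^2\chi\,g_{\kappa,\delta},\qquad \Phi(g)=\Phi_0+\tau\Phi_1+\tau^2\Phi_2+\cdots.
\]

On a flat of $\cT$, the off-diagonal coefficient of $g$ agrees with $\sin(\pm\phi+\tau\cos^2\psi)$ to first order in $\tau$. Since $\psi$ depends only on $s_1$, formula (\ref{cheb}) and the Gauss equation show that $\Phi_1=0$ on $\cT$. By Lemma \ref{second}, for fixed $\eps$ and $\sigma$,
\[
\Phi_1=F(k_u)+2\kappa\,\Gamma(k_0+\sigma k',k_u)
\]
up to an error of order $\kappa^2+\delta$ in $C^1$, where the right side is taken at $\delta=0$. This error vanishes on $\cT$. So it is at most $\kappa\sigma r$ when $\kappa$ and then $\delta$ are small, and Lemma \ref{twist} gives
\begin{equation}\label{Phi1}
|\Phi_1|\leq C\kappa\,(p+\sigma d)+C_\eps r^2 .
\end{equation}

On each of the two $3$--tori, the metric (\ref{torus}) of the flats is pulled back from a flat metric on $\gamma\times\gamma$. Let $b$ be the function of mean zero on $\gamma\times\gamma$ for which $ds_1+db$ is harmonic, and hence parallel. Then $\tilde\psi=\psi\pm\delta b$ is affine on each flat, and its gradient there has length $\delta(1+o(1))$ as $\kappa\to0$. Choose $\chi$ so that on the two tori
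\[
\chi=\frac{\cos4\tilde\psi}{32\,\eps^2\delta^2}.
\]
On $\cT$, the contribution of $\chi$ to $\Phi_2$ is
\[
-\tfrac12\cos^2\phi\;\Delta_\Sigma\chi=\frac{\cos4\psi}{4\eps^2}+o(1),
\]
and the rest of $\Phi_2$ is $\Gamma(k_u,k_u)+o(1)$. Here $o(1)$ refers to $\kappa,\delta\to0$ with $\eps$ and $\sigma$ fixed. By Lemma \ref{twist},
\begin{equation}\label{Phi2}
\Phi_2\geq\frac1{4\eps^2}-C\qquad\text{on }\cT .
\end{equation}

Let $C_*$ denote constants that may depend on every parameter except $\tau$. From Proposition \ref{almost}, (\ref{Phi1}) and (\ref{Phi2}) we get, on all of $\cZ$ and for $\tau>0$,
\begin{align*}
\Phi(g)\geq{}&c\,\kappa^2(p^2+\sigma^2d^2)-C\tau\kappa\,(p+\sigma d)+\tau^2\Bigl(\frac1{4\eps^2}-C\Bigr)\\
&-C_*\bigl(\tau r^2+\tau^2r+\tau^3\bigr).
\end{align*}
Half of the first term, added to the second, is at least $-C\tau^2$. For small $\tau$ the other half, added to the last line, is at least $-\tau^2$. Therefore
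\[
\Phi(g)\geq\tau^2\Bigl(\frac1{4\eps^2}-C\Bigr).
\]
Since $C$ does not depend on $\eps$, this is positive if $\eps$ was chosen small enough. Finally, $g$ is as close to $g_0$ as we wish when $\kappa$, $\delta$ and $\tau$ are small.
\end{proof}

Since $M\cong S^2\times S^2\times\R P^3$, this proves the Main Theorem. The metric on $S^2\times S^2\times S^3$ is the lift to the double cover.

\section*{Almost Riemannian Submersions}

By O'Neill's equation, a positively curved manifold has no Riemannian submersion onto a Riemannian product of two spheres. Our construction shows that it can come arbitrarily close to having one.

\begin{theorem}
For every $t>0$ there is a positively curved metric on $S^2\times S^2\times S^3$ with the following properties. The fibers of the projection onto the product of two unit $2$--spheres have diameter less than $t$, and this projection changes the length of each horizontal vector by a factor between $e^{-t}$ and $e^{t}$.
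\end{theorem}

\begin{proof}
For $g_0$ the projection is a Riemannian submersion onto $S\times S$, and its fibers have diameter $O(\eps)$. By Proposition \ref{surface} we may take $S$ as close to the unit sphere as we like. We then take $\eps$ small, apply Proposition \ref{last}, and pass to the double cover.
\end{proof}

Our argument needs the two commuting actions of $SO(3)$ on the third factor. It does not decide whether $S^2\times S^2\times S^2$ admits positive curvature.

\end{document}
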